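\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{cite,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\var}{\mathrm{var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Exponential integrators of arbitrary order for the Korteweg--de Vries equation with rough data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct explicit, fully discrete exponential integrators for the periodic Korteweg--de Vries equation whose order in time is not limited by the regularity of the solution. For any prescribed $r$ and data in $H^s$, the error in $H^\nu$, $-1/2<\nu<s$, is $O(\tau^r+h^{s-\nu})$, with no condition linking the time step $\tau$ to the mesh size $h$. A step with $N\sim1/h$ modes takes $O(N\log^3(N/\tau))$ operations. If the order is allowed to grow like $\log N$, the error $O(h^{s-\nu})$ is reached at a fixed final time with $N(\log N)^{O(1)}$ operations in total. In $L^2$ this is optimal up to the logarithms.
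\end{abstract}

\section{Introduction}
We study the numerical solution of the Korteweg--de Vries (KdV) equation
\begin{equation}\label{KdV}
\begin{aligned}
&u_t+u_{xxx}+uu_x=0,\quad x\in\Omega=(-\pi,\pi),\quad t>0,\\
&u(x,0)=u_0(x),
\end{aligned}
\end{equation}
with periodic boundary conditions and real data of low regularity. Global well-posedness in $H^s$ is due to Bourgain \cite{Bourgain} for $s\ge0$ and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} for $s\ge-1/2$. On a mesh of size $h$, such a solution can be represented in $H^\nu$, $\nu<s$, with error $O(h^{s-\nu})$. The question is how much work it takes to compute it to that accuracy.

Ostermann and Su \cite{OS} combined a Lawson-type integrator with the Rusanov flux, building on the finite difference analysis in \cite{CLR}. Their explicit scheme has $L^2$ error $O(\tau+h)$ for solutions in $H^3$, provided that the time step satisfies a Courant--Friedrichs--Lewy (CFL) condition $\tau\le h/c$.

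Weaker assumptions are known for discretizations in time. Hofmanov\'a and Schratz \cite{HS} integrated the quadratic term of the Duhamel expansion exactly and obtained first order in $H^1$ for $H^3$ data. Wu and Zhao \cite{WZ} reached first order in $H^\nu$ for data in $H^{\nu+1}$, $\nu>1/2$, and second order in $H^\nu$ for data in $H^{\nu+3}$, $\nu\ge0$. For filtered schemes, Rousset and Schratz \cite{RS} proved order $s/3$ in $L^2$ for data in $H^s$, $0<s\le3$. The best rate for rough data that we know of is that of Li and Wu \cite{LW}, whose $L^2$ error is $O(\tau^s\log(1/\tau))$ for $0<s\le1$. Resonance-based schemes of any order are available \cite{BS,BRS}, but they expand part of the phase in the higher Duhamel iterates, which costs derivatives. In all these results, a higher order in time requires a smoother solution.

Here we remove this restriction. For every $r$ we give an explicit FFT-based scheme with
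\[
\|u_N^n-u(t_n)\|_{H^\nu}=O(\tau^r+h^{s-\nu}),\qquad -\tfrac12<\nu<s,
\]
without a CFL condition. Thus the bound $O(\tau+h)$ of \cite{OS} is attained for $H^1$ data, and for $H^3$ data it becomes $O(\tau^r+h^3)$. The rate in \cite{LW} is replaced by $\tau^r$, and data below $L^2$ are admitted. Up to logarithms, an $L^2$ error $\epsilon$ costs $\epsilon^{-1/s}$ operations, which is optimal. By comparison, the estimate of \cite{OS} leads to $\epsilon^{-2}$ operations for $s=3$. That of \cite{LW} leads to about $\epsilon^{-1/s}$ steps, each involving at least that many modes.

The main point is that the Duhamel iterates of \emph{every} degree can be evaluated to high accuracy in almost linear time. We multiply the datum by $e^{i\theta x}$ with a very small $\theta$. This hardly changes the iterates, but it moves iterates of different degrees to disjoint sets of frequencies. A triangular change of variables then makes their evolution linear, and this change of variables can be read off from a monodromy matrix.

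Several ingredients come from earlier work. The change of variables rests on the Lax pair \cite{Lax}. It is a finite analogue of Gasymov's spectral data for potentials with only positive frequencies \cite{Gasymov} and is related to the perturbation series of Rosales \cite{Rosales}. Computing a monodromy matrix by fast polynomial multiplication is the idea behind the fast nonlinear Fourier transform of Wahls and Poor \cite{WP}; see \cite{Vaibhav} for higher-order versions. Our stability analysis uses a variant of the bilinear estimates of \cite{Bourgain,KPV} in the spaces of \cite{HTT}. Integrability has also produced rigorous schemes for other equations, such as the Ablowitz--Ladik lattice \cite{BG}. For the Benjamin--Ono equation, the scheme of \cite{ACD} is exact in time and has $L^2$ error $O(h^{s-1})$, $s>1$, at cost $O(h^{-3})$. It relies on an explicit solution formula for that equation.

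Our results concern convergence and complexity, and no numerical experiments are reported. Unlike the method of \cite{OS}, the scheme depends on integrability. With the parameters used below, which were chosen to keep the proofs short, it also needs extended precision (Remark \ref{digits}).

Section 2 describes the scheme and states the main theorem. The error analysis is carried out in Section 3, and Section 4 supplies the fast evaluation used in each step. The letter $C$ denotes an absolute constant that may change from line to line; dependence on a Sobolev index is shown by a subscript.

\section{The Fourier spectral method}
For a periodic distribution $v=\sum_k\widehat v_ke^{ikx}$ and $\mu\in\mathbb R$, we use the norm
\[
\|v\|_\mu^2=|\widehat v_0|^2+\sum_{k\ne0}|k|^{2\mu}|\widehat v_k|^2
\]
of the periodic Sobolev space $H^\mu$. We assume that $u_0$ has mean zero. This is no restriction: if the mean is $c$, then $u(x+ct,t)-c$ is a solution with mean zero. For $\mu>-1/2$, the map from smooth real data to solutions of \eqref{KdV} extends continuously from $H^\mu$ to $C([0,T];H^\mu)$ for every $T$ \cite{CKSTT}. We write $u(t)=S(t)u_0$ for this solution.

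Let $0<\tau\le1$, $t_n=n\tau$, $h=2\pi/(2N+1)$ and $X_N=\mathrm{span}\{e^{ikx}:|k|\le N\}$. We denote by $P_N$ the orthogonal projection onto $X_N$ and by $\Pi_N$ the one onto its mean-zero subspace. For a finite sum $f=\sum_\xi f_\xi e^{i\xi x}$ with real frequencies, put
\[
[f]_\xi=f_\xi,\qquad |f|_A=\sum_\xi|f_\xi|,\qquad e^{-t\p_x^3}f=\sum_\xi e^{it\xi^3}f_\xi e^{i\xi x}.
\]

Expanding $S(t)v$ in powers of $v$ gives the Duhamel iterates
\begin{equation}\label{picard}
U_1(t)=e^{-t\p_x^3}v,\qquad
U_j(t)=-\frac12\sum_{l=1}^{j-1}\int_0^te^{-(t-t')\p_x^3}\p_x(U_lU_{j-l})(t')\,dt',\quad j\ge2 .
\end{equation}
One step of the scheme will approximate $U_1(\tau)+\dots+U_p(\tau)$, where $p\ge4$ is an integer. We fix the parameters
\begin{equation}\label{par}
\Lambda=4pN/\tau,\qquad\theta=\Lambda^{-4p},\qquad\varrho=\Lambda^{-9p},\qquad\delta=\Lambda^{-10p^2},
\end{equation}
and for $1\le j\le p$ we set
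\[
\Xi_j=\{k+j\theta:k\in\mathbb Z,\ |k|\le jN\},\qquad X_j^\theta=\mathrm{span}\{e^{i\xi x}:\xi\in\Xi_j\}.
\]
The sets $\Xi_j$ are pairwise disjoint, and their elements satisfy $\theta\le|\xi|\le2pN$. Moreover, $X_l^\theta X_{j-l}^\theta\subset X_j^\theta$. Let $\mathcal X$ be the space of polynomials in an auxiliary variable $z$ of the form
\[
F=\sum_{j=1}^pz^jF_j,\quad F_j\in X_j^\theta,\qquad\text{with norm}\quad|F|_*=\sum_{j=1}^p\varrho^j|F_j|_A .
\]

For $F\in\mathcal X$ and a parameter $\lambda$, define $m_0=1$ and $m_j=m_j(\cdot,\lambda)\in X_j^\theta$ by
\begin{equation}\label{jost}
m_j''-i\lambda m_j'=-\frac16\sum_{l=1}^jF_lm_{j-l},\qquad\text{that is,}\qquad
[m_j]_\xi=\frac{\big[\sum_{l=1}^jF_lm_{j-l}\big]_\xi}{6\xi(\xi-\lambda)} .
\end{equation}
The coefficients of $m_j$ are rational in $\lambda$, with poles only in $\Xi_1\cup\dots\cup\Xi_j$. In particular, $m_0,\dots,m_{j-1}$ are regular at the points of $\Xi_j$. We can therefore define $\Phi_j(F)\in X_j^\theta$ by
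\begin{equation}\label{Phi}
[\Phi_j(F)]_\lambda=\Big[\sum_{l=1}^jF_l\,m_{j-l}(\cdot,\lambda)\Big]_\lambda,\qquad\lambda\in\Xi_j .
\end{equation}
This map is triangular:
\[
\Phi_j(F)=F_j+\Gamma_j(F_1,\dots,F_{j-1}),\qquad\Gamma_1=0,\quad\Gamma_2(F_1)=\tfrac16(\p_x^{-1}F_1)^2,\quad\dots
\]
Lemma \ref{linear} shows that in the variables $\Phi_j$ the evolution is given by $e^{-t\p_x^3}$. So we transform, apply the exponential, and transform back by forward substitution. With the explicit approximation $\widetilde\Gamma_j$ of $\Gamma_j$ constructed in Section 4, the scheme is $u_N^0=P_Nu_0$ and, for $n\ge0$,
\begin{equation}\label{sch}
\begin{aligned}
V_1&=e^{-\tau\p_x^3}\big(e^{i\theta x}u_N^n\big),\\
V_j&=e^{-\tau\p_x^3}\,\widetilde\Gamma_j\big(e^{i\theta x}u_N^n,0,\dots,0\big)-\widetilde\Gamma_j(V_1,\dots,V_{j-1}),\qquad j=2,\dots,p,\\
u_N^{n+1}&=\Pi_N\,\mathrm{Re}\sum_{j=1}^pe^{-ij\theta x}V_j .
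\end{aligned}
\end{equation}
Apart from the shift $\theta$ and the approximation of $\Gamma_2$, the sum $V_1+V_2$ is the integrator of \cite{HS}. In the following statements, an operation is an arithmetic operation or an evaluation of the exponential function.

\begin{theorem}\label{main}
Let $-1/2<\nu<s$ and $T>0$, and let $u_0\in H^s$ be real with mean zero. There are positive constants $M$, $\tau_0$ and $h_0$, depending only on $s$, $\nu$, $T$ and $\sup_{0\le t\le T}\|u(t)\|_s$, such that for all integers $p\ge\max\{4,\nu\}$, all $\tau\le\tau_0$ and all $h\le h_0$ the scheme \eqref{sch} satisfies
\begin{equation}\label{error}
\|u_N^n-u(t_n)\|_\nu\le M\Big((\tau/\tau_0)^{p/3-1}+h^{s-\nu}\Big),\qquad n\tau\le T .
\end{equation}
One step takes at most $Cp^{10}N\log^3(4pN/\tau)$ operations.
\end{theorem}

The choice $p\ge3r+3$ gives order $r$ in time. Since the constants do not depend on $p$, one can also keep $\tau$ fixed and increase $p$.

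\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main}, take
\[
\tau=T/\lceil8T/\tau_0\rceil,\qquad p=\big\lceil\max\{4,\nu,(s-\nu)\log_2N\}\big\rceil .
\]
Then \eqref{sch} approximates $u(T)$ in $H^\nu$ with error $O(N^{\nu-s})$, using $O(N\log^{13}N)$ operations in total.
\end{corollary}
\begin{proof}
We have $(\tau/\tau_0)^{p/3-1}\le8\cdot2^{-p}\le8N^{\nu-s}$, and the number of steps does not depend on $N$.
\end{proof}

\begin{remark}
For $\nu=0$, only the logarithmic factor in Corollary \ref{cor} can be improved. Consider a deterministic algorithm that reads at most $N$ real linear functionals of $u_0$, possibly chosen adaptively. The real mean-zero elements of $X_N$ form a space of dimension $2N$. Hence one of them, say $v$ with $\|v\|_s=1$, is annihilated by all the functionals read on the input $0$. The algorithm returns the same answer for $v$ and for $0$, while $\|S(T)v\|_0=\|v\|_0\ge N^{-s}$ by conservation of the $L^2$ norm. For one of these two inputs its error is at least $N^{-s}/2$.
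\end{remark}

\section{Error estimate}
We first collect estimates for the exact flow and for the change of variables. We then bound the error of one step and sum over the steps.

\subsection{Some lemmas}
For a compact interval $J$ and $f:J\to\mathbb C$, let
\[
|f|_\var=\sup_{r_0<\dots<r_n\text{ in }J}\Big(\sum_{l=1}^n|f(r_l)-f(r_{l-1})|^2\Big)^{1/2},\qquad\|f\|_\var=\sup_J|f|+|f|_\var .
\]
Following \cite{HTT}, we use the Banach space $Y^\mu(J)$ of all
\begin{equation}\label{Y}
w=\sum_{k\ne0}f_k(t)e^{i(kx+k^3t)}\qquad\text{with}\qquad\|w\|_{Y^\mu(J)}^2=\sum_{k\ne0}|k|^{2\mu}\|f_k\|_\var^2<\infty .
\end{equation}
Its elements may have jumps in time. The norm dominates $\sup_J\|w(t)\|_\mu$, equals $\|v\|_\mu$ for $w=e^{-t\p_x^3}v$, and is subadditive over two closed intervals with a common endpoint. Finite sums over $k$ are dense.

\begin{lemma}[Bourgain \cite{Bourgain}]\label{L4}
If $w=\sum_kf_k(t)e^{i(kx+k^3t)}$ on $\Omega\times\mathbb R$, then
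\[
\|w\|_{L^4(\Omega\times\mathbb R)}^2\le C\sum_k\|f_k\|_{H^{1/3}(\mathbb R)}^2 .
\]
\end{lemma}

For $J=[a,b]$ put
\[
B(v,w)(t)=-\frac12\int_a^te^{-(t-t')\p_x^3}\p_x(vw)(t')\,dt' .
\]
The next lemma adapts the argument of \cite{Bourgain,KPV} to the norm \eqref{Y}.

\begin{lemma}\label{bil}
Let $\mu>-1/2$ and $|J|\le1$. Then $B$ extends from finite sums to $Y^\mu(J)\times Y^\mu(J)$, and there is a constant $C_\mu\ge1$ such that
\[
\|B(v,w)\|_{Y^\mu(J)}\le C_\mu|J|^{1/3}\|v\|_{Y^\mu(J)}\|w\|_{Y^\mu(J)} .
\]
\end{lemma}
\begin{proof}
Extend all functions by zero outside $J$. For a scalar function $f$ and $y>0$,
\[
\int_{\mathbb R}|f(t+y)-f(t)|^2dt=\int_0^y\sum_{n\in\mathbb Z}|f(t+ny+y)-f(t+ny)|^2dt\le2y\|f\|_\var^2 .
\]
Plancherel's theorem with $y=1/L$ bounds the integral of $|\widehat f|^2$ over $L\le|\omega|\le2L$ by $CL^{-1}\|f\|_\var^2$. We sum dyadically and, for the second inequality below, use $\|f\|_{L^2}^2\le|J|\,\|f\|_\var^2$ in the range $|\omega|\le1/|J|$. This gives
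\begin{equation}\label{mod}
\int_{|\omega|\ge L}|\widehat f(\omega)|^2d\omega\le CL^{-1}\|f\|_\var^2,\qquad\|f\|_{H^{1/3}(\mathbb R)}^2\le C|J|^{1/3}\|f\|_\var^2 .
\end{equation}

We claim that finite sums $w_1,w_2,w_3$ of the form \eqref{Y} satisfy
\begin{equation}\label{tri}
\Big|\iint w_1w_2\,\p_xw_3\,dx\,dt\Big|\le C_\mu|J|^{1/3}\|w_1\|_{Y^\mu}\|w_2\|_{Y^\mu}\|w_3\|_{Y^{-\mu}} .
\end{equation}
Suppose first that $w_l$ has frequencies $K_l\le|k|<2K_l$, and let $L=K_1K_2K_3$. Split each coefficient $f_k$ into a low part, with time frequencies $|\omega|<L$, and a high part. If $k_1+k_2+k_3=0$, then $|k_1^3+k_2^3+k_3^3|=3|k_1k_2k_3|\ge3L$. So the product of the three low parts has integral zero. What remains is a sum of three products, each containing a high part. We estimate that factor in $L^2$ and the other two in $L^4$. By \eqref{mod} and Lemma \ref{L4}, the integral is at most
\[
CK_3L^{-1/2}|J|^{1/3}\prod_{l=1}^3\|w_l\|_{Y^0}\le C_\mu|J|^{1/3}\Big(\frac{K_3}{K_1K_2}\Big)^{\mu+1/2}\|w_1\|_{Y^\mu}\|w_2\|_{Y^\mu}\|w_3\|_{Y^{-\mu}} .
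\]
The integral vanishes unless the two largest $K_l$ are comparable, and in that case $K_3/(K_1K_2)\le C/\min_lK_l$. For general $w_l$ we decompose dyadically. The sum over the smallest $K_l$ is geometric, and the Cauchy--Schwarz inequality handles the other two. This proves \eqref{tri}.

Now let $v,w$ be finite sums, write $B(v,w)=\sum_kb_k(t)e^{i(kx+k^3t)}$, and put $\beta^2=\sum_k|k|^{2\mu}|b_k|_\var^2$. Each $b_k$ is Lipschitz and vanishes at $a$, so $\|B(v,w)\|_{Y^\mu}\le2\beta<\infty$. By duality in $\ell^2$, there is a step function $g_k=\sum_lc_l\mathbf 1_{[r_{l-1},r_l)}$ with $\sum_l|c_l|^2\le1$ and $\int b_k'g_k\,dt\ge|b_k|_\var/2$. It satisfies $\|g_k\|_\var\le3$. Take
\[
w_3=\sum_k|k|^{2\mu}|b_k|_\var\,g_k(t)e^{-i(kx+k^3t)} .
\]
Then $\|w_3\|_{Y^{-\mu}}\le3\beta$ and $\beta^2/2\le\frac1{4\pi}|\iint vw\,\p_xw_3\,dx\,dt|$. The lemma follows from \eqref{tri}.
\end{proof}

By density, the extended integral $B$ is still additive over subintervals, and it is unaffected by changing $v$ or $w$ at finitely many times. From now on, $C_\mu$ is the constant in the statement of Lemma \ref{bil}.

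\begin{lemma}\label{series}
Let $\mu>-1/2$, let $v\in H^\mu$ be real with mean zero, and let $J=[0,\ell]$ with $\ell\le1$ and $4C_\mu\ell^{1/3}\|v\|_\mu\le\gamma\le1/2$. Then $w(t)=S(t)v$ satisfies $w=U_1+B(w,w)$ in $Y^\mu(J)$, and
\[
\|w\|_{Y^\mu(J)}\le2\|v\|_\mu,\qquad\Big\|w-\sum_{j=1}^pU_j\Big\|_{Y^\mu(J)}\le2\gamma^p\|v\|_\mu .
\]
\end{lemma}
\begin{proof}
We have $U_j=\sum_lB(U_l,U_{j-l})$. Lemma \ref{bil} and induction give
\[
\|U_j\|_{Y^\mu}\le c_{j-1}(C_\mu\ell^{1/3})^{j-1}\|v\|_\mu^j\le\gamma^{j-1}\|v\|_\mu ,
\]
where $c_j\le4^j$ are the Catalan numbers. Hence $w^*=\sum_jU_j$ solves $w^*=U_1+B(w^*,w^*)$ and obeys both bounds.

It remains to show that $w^*=w$. If $v$ is smooth, then $w$ is smooth, lies in $Y^\mu(J)$ and solves the same equation. Thus $w-w^*=B(w+w^*,w-w^*)$, and Lemma \ref{bil}, applied on successive short subintervals, yields $w=w^*$. For general $v$, apply this to $P_nv$ and let $n\to\infty$. Both sides converge, because $S(t)$ is continuous, each $U_j$ is continuous in $v$, and the series converges uniformly in $n$.
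\end{proof}

We turn to the change of variables. For $v\in X_N$, let $U_j^\theta$ be the iterates \eqref{picard} with $v$ replaced by $e^{i\theta x}v$. Then $U^\theta(t)=\sum_{j=1}^pz^jU_j^\theta(t)$ belongs to $\mathcal X$, solves the KdV equation modulo $z^{p+1}$, and has initial value $ze^{i\theta x}v$.

\begin{lemma}\label{linear}
For $1\le j\le p$ we have $\Phi_j(U^\theta(t))=e^{-t\p_x^3}\Phi_j(U^\theta(0))$. Consequently, for $j\ge2$,
\begin{equation}\label{exact}
U_j^\theta(\tau)=e^{-\tau\p_x^3}\Gamma_j(e^{i\theta x}v,0,\dots,0)-\Gamma_j\big(U_1^\theta(\tau),\dots,U_{j-1}^\theta(\tau)\big).
\end{equation}
\end{lemma}
\begin{proof}
Write $U=U^\theta$ and compute modulo $z^{p+1}$. The operators
\[
\mathcal L=-\p_x^2-\tfrac16U,\qquad\mathcal P=-4\p_x^3-U\p_x-\tfrac12U_x
\]
satisfy $\mathcal P\mathcal L-\mathcal L\mathcal P=\frac16(U_{xxx}+UU_x)=\p_t\mathcal L$. Let $\lambda\notin\Xi_1\cup\dots\cup\Xi_p$, and put $\psi=e^{-i\lambda x/2}\sum_{j=0}^pz^jm_j$, where $m_j$ is given by \eqref{jost} with $F=U(t)$. Then $(\mathcal L-\lambda^2/4)\psi=0$. Differentiating in $t$, we see that
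\[
\chi=\psi_t-\mathcal P\psi-\tfrac i2\lambda^3\psi
\]
also satisfies $(\mathcal L-\lambda^2/4)\chi=0$. So the coefficients of $e^{i\lambda x/2}\chi$ in powers of $z$ obey the recursion \eqref{jost}. The coefficient of $z^j$ lies in $X_j^\theta$ for $j\ge1$, and that of $z^0$ vanishes. Hence $\chi=0$.

For $\xi\in\Xi_j$, the coefficient of $z^je^{i(\xi-\lambda/2)x}$ in this identity gives
\[
\p_t[m_j]_\xi=\Big(4i(\xi-\lambda/2)^3+\tfrac i2\lambda^3\Big)[m_j]_\xi+g(t,\lambda).
\]
Here $g$ involves only $m_0,\dots,m_{j-1}$, so it is regular at $\lambda=\xi$. Multiply by $6\xi(\xi-\lambda)$ and let $\lambda\to\xi$. By \eqref{jost} and \eqref{Phi}, we obtain $\p_t[\Phi_j(U)]_\xi=i\xi^3[\Phi_j(U)]_\xi$, as claimed.
\end{proof}

\begin{lemma}\label{lip}
Let $\Gamma(F)=\sum_{j=2}^pz^j\Gamma_j(F_1,\dots,F_{j-1})$. If $|F|_*,|F'|_*\le\theta^2$, then
\[
|\Gamma(F)-\Gamma(F')|_*\le\tfrac12|F-F'|_* .
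\]
\end{lemma}
\begin{proof}
Iterating \eqref{jost} and writing $\sigma_q=\xi_1+\dots+\xi_q$, we find
\[
\Gamma_j=\sum_{n=2}^j\ \sum_{l_1+\dots+l_n=j}\ \sum_{\xi_q\in\Xi_{l_q}}\frac{[F_{l_1}]_{\xi_1}\cdots[F_{l_n}]_{\xi_n}}{\prod_{q=1}^{n-1}6\sigma_q(\sigma_q-\sigma_n)}\,e^{i\sigma_nx}.
\]
For $q<n$, both $\sigma_q$ and $\sigma_n-\sigma_q$ lie in $\Xi_1\cup\dots\cup\Xi_p$, so they have modulus at least $\theta$. The $n$-linear part of $\Gamma$ therefore has norm at most $(6\theta^2)^{1-n}$ with respect to $|\cdot|_*$. On the given ball, the Lipschitz constant is at most $\sum_{n\ge2}n6^{1-n}=11/25$.
\end{proof}

The last lemma is proved in Section 4, independently of the rest of this section.

\begin{lemma}\label{fast}
For $2\le j\le p$, the coefficients of $\widetilde\Gamma_j(F_1,\dots,F_{j-1})\in X_j^\theta$ can be computed from those of $F_1,\dots,F_{j-1}$ in $Cp^9N\log^3\Lambda$ operations. There is an absolute constant $\Lambda_0$ such that, if $\Lambda\ge\Lambda_0$ and $\sum_{l<j}\varrho^l|F_l|_A\le1$, then
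\[
\big|\widetilde\Gamma_j(F_1,\dots,F_{j-1})-\Gamma_j(F_1,\dots,F_{j-1})\big|_A\le\delta .
\]
\end{lemma}

\subsection{Local error analysis}
By construction, every $u_N^n$ is a real mean-zero element of $X_N$. We compare one step with the projected exact flow and set
\begin{equation}\label{local}
\zeta^{n+1}=u_N^{n+1}-P_NS(\tau)u_N^n .
\end{equation}

\begin{lemma}\label{localer}
Let $\nu>-1/2$, $p\ge\max\{4,\nu\}$, $\Lambda\ge\Lambda_0$ and $R\ge1$. If $\|u_N^n\|_\nu\le R$ and $\gamma=4C_\nu R\tau^{1/3}\le1/2$, then
\[
\|\zeta^{n+1}\|_\nu\le3R\gamma^p .
\]
\end{lemma}
\begin{proof}
Write $v=u_N^n$. The hypotheses imply $2R\tau\le1$, so the Cauchy--Schwarz inequality gives $|v|_A\le2N\|v\|_{-1/2}\le N/\tau$.

We first estimate the effect of the shift. Replace $\theta$ by a complex variable $\vartheta$ and put $a_j(t,\vartheta)=e^{-ij\vartheta x}U_j^\vartheta(t)\in X_{jN}$. These functions are determined by \eqref{picard}, with $\p_x$ acting on the $k$th mode of the $j$th iterate as $i(k+j\vartheta)$. They are entire in $\vartheta$. For $|\vartheta|\le\Lambda^{-2}$ and $|k|\le jN$,
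\[
|k+j\vartheta|\le2pN,\qquad|\mathrm{Im}\,(k+j\vartheta)^3|\le3(2pN)^2j\Lambda^{-2}\le j .
\]
Hence $|a_1(t)|_A\le e^t|v|_A$ and
\[
|a_j(t)|_A\le pN\sum_{l=1}^{j-1}\int_0^te^{j(t-t')}|a_l(t')|_A|a_{j-l}(t')|_A\,dt' .
\]
By induction,
\begin{equation}\label{crude}
|a_j(t,\vartheta)|_A\le e^{jt}|v|_A^j(pNt)^{j-1}\le(\Lambda^2/4)^j,\qquad0\le t\le\tau .
\end{equation}
Thus $\sum_{j\le p}(a_j(\tau,\vartheta)-a_j(\tau,0))$ has norm at most $\Lambda^{2p}$ on the disc $|\vartheta|\le\Lambda^{-2}$. The Schwarz lemma yields
\begin{equation}\label{shift}
\Big|\sum_{j=1}^p\big(e^{-ij\theta x}U_j^\theta(\tau)-U_j(\tau)\big)\Big|_A\le\Lambda^{2p+2}\theta=\Lambda^{2-2p}.
\end{equation}
From \eqref{crude} we also get $|U^\theta(t)|_*\le\varrho\Lambda^2/2\le\theta^2/2$ for $0\le t\le\tau$.

Next we estimate the effect of using $\widetilde\Gamma_j$. Let $V^{[j]}=\sum_{l\le j}z^lV_l$ and $U^{[j]}=\sum_{l\le j}z^lU_l^\theta(\tau)$. We show by induction that $|V^{[j]}-U^{[j]}|_*\le\delta$. For $j=1$ the difference is zero. If the claim holds for $j-1$, then $|V^{[j-1]}|_*\le\theta^2/2+\delta\le\theta^2$. Lemma \ref{fast} therefore applies to all evaluations in \eqref{sch} up to stage $j$. Subtracting \eqref{exact} and using Lemma \ref{lip}, we get
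\[
|V^{[j]}-U^{[j]}|_*\le\big|\Gamma(V^{[j-1]})-\Gamma(U^{[j-1]})\big|_*+2\delta\sum_{l=2}^j\varrho^l\le\frac\delta2+\frac\delta2 .
\]
It follows that $\sum_j|V_j-U_j^\theta(\tau)|_A\le\varrho^{-p}\delta=\Lambda^{-p^2}$.

The $U_j$ are real with mean zero, and neither $\mathrm{Re}$ nor $\Pi_N$ increases $|\cdot|_A$. Together with \eqref{shift} and $p\ge\max\{4,\nu\}$, this gives
\begin{equation}\label{eval}
\Big\|u_N^{n+1}-P_N\sum_{j=1}^pU_j(\tau)\Big\|_\nu\le N^p\big(\Lambda^{-p^2}+\Lambda^{2-2p}\big)\le N^p\Lambda^{-p}\le\tau^p\le R\gamma^p .
\end{equation}
By Lemma \ref{series}, the iterates of degree greater than $p$ contribute at most $2R\gamma^p$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
A step consists of $2(p-1)$ evaluations of maps $\widetilde\Gamma_j$ and $O(p^2N)$ further operations, so Lemma \ref{fast} gives the cost.

For the error, adding up the projection errors of the individual steps would lose a factor $1/\tau$. We avoid this by writing the numerical solution as the solution of a perturbed integral equation, a device also used in \cite{LW}. All the projections are then represented by one bounded operator on $Y^\nu$.

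Put
\[
R=1+\sup_{0\le t\le T}\|u(t)\|_s,\qquad C_*=\max\{C_\nu,C_s\},\qquad\ell=(48C_*R)^{-3},\qquad q_*=\lceil2T/\ell\rceil,
\]
and
\[
\varepsilon=4R\big((\tau/\ell)^{p/3-1}+N^{\nu-s}\big).
\]
Choose $\tau_0\le\min\{\ell,1/\Lambda_0\}$ and $h_0$ such that $2^{q_*+1}\varepsilon\le1$ for $p=4$, $\tau\le\tau_0$ and $h\le h_0$. The same inequality then holds for all $p\ge4$, and $\Lambda\ge\Lambda_0$. By Lemma \ref{localer},
\begin{equation}\label{zeta}
\|u_N^k\|_\nu\le R\quad\Longrightarrow\quad\|\zeta^{k+1}\|_\nu\le R(\tau/\ell)^{p/3}\le R .
\end{equation}
By Lemma \ref{series}, $\|u\|_{Y^s(J)}\le2(R-1)$ on every interval $J\subset[0,T]$ of length at most $\ell$.

Define
\[
w(t)=S(t-t_k)u_N^k\quad\text{for }t_k\le t<t_{k+1},\qquad\eta=w-u .
\]
Group the time steps in $[0,T]$ into consecutive blocks of $\lfloor\ell/\tau\rfloor$ steps, the last one possibly shorter. There are at most $q_*$ blocks. Suppose that the $q$th block starts at $t_a$ and that
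\begin{equation}\label{start}
\|\eta(t_a)\|_\nu\le(2^q-1)\varepsilon .
\end{equation}
This holds for $q=1$, since $\|P_Nu_0-u_0\|_\nu\le RN^{\nu-s}$. We prove by induction on $n$ that
\begin{equation}\label{claim}
\|\eta\|_{Y^\nu([t_a,t_n])}\le(2^{q+1}-1)\varepsilon
\end{equation}
for all $t_n$ in this block. At the end of the block, this gives \eqref{start} for the next one.

For $n=a$, \eqref{claim} follows from \eqref{start}. Assume it for $n-1$, and let $J=[t_a,t_n]$. The right-hand side of \eqref{claim} is at most $1$. Hence $\|u_N^k\|_\nu\le R$ for $a\le k<n$, and $\|w\|_{Y^\nu([t_a,t_{n-1}])}\le2R$. On $[t_{n-1},t_n]$, the function $w$ is an exact solution of norm at most $2R$, modified at $t_n$ by the jump $\zeta^n-(I-P_N)S(\tau)u_N^{n-1}$. This jump has $H^\nu$ norm at most $3R$, so it contributes at most $6R$ in $Y^\nu$. Therefore
\begin{equation}\label{apriori}
\|w\|_{Y^\nu(J)}\le10R,\qquad\|w+u\|_{Y^\nu(J)}\le12R .
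\end{equation}

For $f\in Y^\nu(J)$ and $t\in J$ with $t_k\le t<t_{k+1}$, let
\[
(\mathcal Gf)(t)=f(t)-e^{-(t-t_k)\p_x^3}(I-P_N)f(t_k).
\]
In the representation \eqref{Y}, the subtracted term is obtained by composing the coefficients of $(I-P_N)f$ with the nondecreasing map $t\mapsto t_k$. Such a composition does not increase $\|\cdot\|_\var$. Thus
\begin{equation}\label{G}
\|\mathcal Gf\|_{Y^\nu(J)}\le2\|f\|_{Y^\nu(J)},\qquad\|u-\mathcal Gu\|_{Y^\nu(J)}\le\|(I-P_N)u\|_{Y^\nu(J)}\le2RN^{\nu-s}.
\end{equation}

Let $B$ be the Duhamel integral on $J$ and put $Z(t)=e^{t\p_x^3}B(w,w)(t)$. For $a\le k<n$, Lemma \ref{series} and \eqref{local} give
\begin{align*}
e^{t\p_x^3}w(t)&=e^{t_k\p_x^3}u_N^k+Z(t)-Z(t_k),\qquad t_k\le t<t_{k+1},\\
e^{t_{k+1}\p_x^3}u_N^{k+1}&=e^{t_k\p_x^3}u_N^k+P_N\big(Z(t_{k+1})-Z(t_k)\big)+e^{t_{k+1}\p_x^3}\zeta^{k+1}.
\end{align*}
Summing the second identity and inserting the result into the first, we obtain on $J$
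\[
w=e^{-(t-t_a)\p_x^3}u_N^a+\mathcal GB(w,w)+g,\qquad g(t)=\sum_{t_a<t_k\le t}e^{-(t-t_k)\p_x^3}\zeta^k .
\]
The sum has at most $\ell/\tau$ terms, so \eqref{zeta} gives $\|g\|_{Y^\nu(J)}\le2R(\tau/\ell)^{p/3-1}$. Applying $\mathcal G$ to Duhamel's formula for $u$ gives $\mathcal Gu=e^{-(t-t_a)\p_x^3}P_Nu(t_a)+\mathcal GB(u,u)$. By subtraction,
\[
\eta=e^{-(t-t_a)\p_x^3}P_N\eta(t_a)+\mathcal GB(w+u,\eta)+g-(u-\mathcal Gu).
\]
Lemma \ref{bil}, \eqref{apriori} and \eqref{G} now yield
\[
\|\eta\|_{Y^\nu(J)}\le\|\eta(t_a)\|_\nu+24C_*R\,\ell^{1/3}\|\eta\|_{Y^\nu(J)}+\frac\varepsilon2 .
\]
Since $24C_*R\,\ell^{1/3}=1/2$, we conclude that $\|\eta\|_{Y^\nu(J)}\le2\|\eta(t_a)\|_\nu+\varepsilon$. With \eqref{start}, this proves \eqref{claim}.

Hence $\|u_N^n-u(t_n)\|_\nu\le2^{q_*+1}\varepsilon$ whenever $n\tau\le T$. As $\tau_0\le\ell$ and $1/N\le h$, the estimate \eqref{error} holds with $M=2^{q_*+3}R$. \qed

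\section{Fast evaluation of the scheme}
We now construct $\widetilde\Gamma_j$ and prove Lemma \ref{fast}. Let $F=\sum_{l<j}z^lF_l$, so that $\Gamma_j=\Phi_j(F)$. The construction makes sense for every such $F$. In the estimates we assume $|F|_*\le1$. Matrices are measured in the Euclidean operator norm.

\medskip
\emph{Step 1: reduction to a monodromy matrix.} Let $W(\lambda,z)=\sum_{l\ge0}z^lW_l(\lambda)$ be the solution operator from $x=0$ to $x=2\pi$ of
\begin{equation}\label{ode}
y'=\big(i\lambda E+G(x,z)\big)y,\qquad E=\begin{pmatrix}0&0\\0&1\end{pmatrix},\quad G=\begin{pmatrix}0&1\\-F/6&0\end{pmatrix}.
\end{equation}
Fix $\lambda\in\Xi_j$ and put $y_n=(m_n(0),m_n'(0))^{\mathsf T}$ for $n<j$, so that $y_0=(1,0)^{\mathsf T}$. Consider the solution of \eqref{ode} with initial value $\sum_{n<j}z^ny_n$. By \eqref{jost}, its coefficient of $z^n$ is $(m_n,m_n')^{\mathsf T}$ for $n<j$. Since $m_n(x+2\pi)=e^{2\pi in\theta}m_n(x)$, we get
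\begin{equation}\label{rec}
y_n=A_n\sum_{l=1}^nW_l\,y_{n-l},\qquad A_n=\big(e^{2\pi in\theta}I-W_0\big)^{-1},\qquad1\le n<j .
\end{equation}
Here
\[
W_0=\begin{pmatrix}1&\int_0^{2\pi}e^{i\lambda x}dx\\0&e^{2\pi ij\theta}\end{pmatrix}.
\]
The diagonal entries of $e^{2\pi in\theta}I-W_0$ have modulus at least $4\theta$. So $A_n$ exists and $\|A_n\|\le C\theta^{-2}$.

The coefficient of $z^j$ in the same solution vanishes at $x=0$, and its second component $f$ satisfies $f'-i\lambda f=-\frac16\sum_{l<j}F_lm_{j-l}$. The elements of $\Xi_j$ differ by integers, so integration gives $f(2\pi)=-\frac\pi3e^{2\pi i\lambda}[\Gamma_j]_\lambda$. Therefore
\begin{equation}\label{out}
[\Gamma_j]_\lambda=-\frac3\pi\,e^{-2\pi i\lambda}\,(0,1)\sum_{l=1}^jW_l\,y_{j-l}.
\end{equation}
It remains to approximate $W_1,\dots,W_j$ at all $\lambda\in\Xi_j$ simultaneously.

\medskip
\emph{Step 2: approximation by trigonometric polynomials.} Let $Q$ be the smallest power of two with $Q\ge8\pi pN$, and put
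\[
\Delta=2\pi/Q,\qquad d=\lceil30p^2\log_2\Lambda\rceil .
\]
Then $2pN\Delta\le1/2$. For $0\le a<Q$, let $D_a(r,\alpha,z)$ solve
\begin{equation}\label{cell}
\p_rD_a=\big(i\alpha E+\Delta\,G(a\Delta+r\Delta,z)\big)D_a,\qquad D_a|_{r=0}=I .
\end{equation}
Then $W(\lambda,z)$ is the product $D_{Q-1}\cdots D_0$, evaluated at $r=1$ and $\alpha=\lambda\Delta$. Each $D_a$ is entire in its three arguments, and its coefficient of $r^n$ has degree at most $n$ in $\alpha$. We write
\[
D_a(r,\alpha,z)=e^{i\alpha rE}+\sum_{0\le q\le n}Z_{a,n,q}(z)\,r^n\alpha^q .
\]
For complex $|r|\le2$, $|\alpha|\le2$ and $|z|\le\varrho$, we have $|F(a\Delta+r\Delta,z)|\le e^{4pN\Delta}\le e$, and hence $\|G\|\le1$. Variation of constants and Gronwall's inequality on the segment from $0$ to $r$ give $\|D_a-e^{i\alpha rE}\|\le C\Delta$. By Cauchy's estimates,
\begin{equation}\label{cauchy}
\|Z_{a,n,q}(z)\|\le C\Delta\,2^{-n-q},\qquad|z|\le\varrho .
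\end{equation}

Let $g_q$ be the Taylor polynomial of degree $d$ of $(\arcsin y)^q$ at $y=0$. The Taylor coefficients of this function are nonnegative and sum to $(\pi/2)^q$. For real $\alpha$ it follows that
\begin{equation}\label{arcsin}
|g_q(\sin\alpha)|\le(\pi/2)^q,\qquad\text{and}\qquad|g_q(\sin\alpha)-\alpha^q|\le(\pi/2)^q2^{-d}\quad\text{if }|\alpha|\le\tfrac12 .
\end{equation}
Define
\[
\widetilde D_a(\alpha,z)=e^{i\alpha E}+\sum_{0\le q\le n\le d}Z_{a,n,q}(z)\,g_q(\sin\alpha),\qquad
\widetilde D_{Q-1}\cdots\widetilde D_0=\sum_{l\ge0}z^l\widetilde W_l(\alpha).
\]
Each $\widetilde D_a$ is a trigonometric polynomial in $\alpha$ of degree at most $d$. \emph{We define $\widetilde\Gamma_j$ by \eqref{rec} and \eqref{out}, with $W_l(\lambda)$ replaced by $\widetilde W_l(\lambda\Delta)$ for $1\le l\le j$.} The matrices $A_n$ are left unchanged.

\medskip
\emph{Step 3: accuracy.} Let $\lambda\in\Xi_j$, $\alpha=\lambda\Delta\in[-\frac12,\frac12]$ and $|z|\le\varrho$. The matrix $e^{i\alpha E}$ is unitary and $\pi/4<1$, so \eqref{cauchy} and \eqref{arcsin} give
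\[
\|D_a(1,\alpha,z)\|,\ \|\widetilde D_a(\alpha,z)\|\le1+C\Delta,\qquad\|\widetilde D_a(\alpha,z)-D_a(1,\alpha,z)\|\le C\Delta2^{-d}.
\]
Since $Q\Delta=2\pi$, both products are bounded by $C$, and by telescoping they differ by at most $C2^{-d}$. Cauchy's estimates in $z$ yield
\[
\|W_l(\lambda)\|,\ \|\widetilde W_l(\alpha)\|\le C\varrho^{-l},\qquad\|\widetilde W_l(\alpha)-W_l(\lambda)\|\le C2^{-d}\varrho^{-l}.
\]
By \eqref{rec}, the sum in \eqref{out} expands into $2^{j-1}$ products of the form $W_{l_1}A_{j-l_1}W_{l_2}\cdots W_{l_n}y_0$ with $l_1+\dots+l_n=j$. We replace the factors $W_l$ one at a time and sum over the at most $\Lambda$ points of $\Xi_j$. This gives
\[
|\widetilde\Gamma_j-\Gamma_j|_A\le\Lambda\,2^{-d}\big(C\theta^{-2}\varrho^{-1}\big)^p\le C^p\Lambda^{1-13p^2}.
\]
The right-hand side is at most $\delta$ once $\Lambda$ exceeds an absolute constant $\Lambda_0$.

\medskip
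\emph{Step 4: cost.} All calculations are done modulo $z^{j+1}$, in the following order.
\begin{enumerate}
\item Compute the Taylor coefficients $G_{a,n}$, $n\le d$, of $r\mapsto G(a\Delta+r\Delta,z)$ for all $a$. They are determined by the values $\p_x^nF_l(a\Delta)$, which require $O(pd)$ FFTs of length $Q$.
\item Compute the coefficients $D_{a,n}$ of $r^n$ in $D_a$ for $n\le d$, as polynomials in $\alpha$ and $z$. By \eqref{cell},
\[
D_{a,0}=I,\qquad(n+1)D_{a,n+1}=i\alpha ED_{a,n}+\Delta\sum_{b=0}^nG_{a,b}D_{a,n-b}.
\]
Subtracting $(i\alpha E)^n/n!$ gives the $Z_{a,n,q}$. The cost is $O(p^2d^3)$ for each $a$.
\item Compute the Fourier coefficients of $g_q(\sin\alpha)$ for $q\le d$, in $O(d^3)$ operations. Those of $\widetilde D_a$ then take $O(pd^2)$ operations for each $a$.
\item Multiply the $\widetilde D_a$ along a balanced binary tree, as in \cite{WP}, using the FFT for each product of trigonometric polynomials. Each of the $\log_2Q$ levels costs $O(p^2dQ\log(dQ))$.
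\item Evaluate $\widetilde W_1,\dots,\widetilde W_j$ at $\alpha=(k+j\theta)\Delta$, $|k|\le jN$. To do so, multiply the $n$th Fourier coefficient by $e^{inj\theta\Delta}$, add the coefficients whose indices agree modulo $Q$, and apply an FFT of length $Q$. The cost is $O(pQ(d+\log Q))$.
\item Apply \eqref{rec} and \eqref{out}, at cost $O(p^2)$ for each $\lambda\in\Xi_j$.
\end{enumerate}
Since $\log(dQ)\le Cd$, the total is at most $Cp^2d^3Q\le Cp^9N\log^3\Lambda$. This completes the proof of Lemma \ref{fast}. \qed

\begin{remark}\label{digits}
Theorem \ref{main} is stated in exact arithmetic. The small shift $\theta$ causes cancellation in \eqref{sch}, so double precision does not suffice for the parameters \eqref{par}. The number of digits needed is nevertheless only polylogarithmic. By \eqref{cauchy} and \eqref{arcsin}, the bound $\|\widetilde D_a\|\le1+C\Delta$ holds for all real $\alpha$ and $|z|\le\varrho$. Hence the coefficients of all partial products in the tree are at most $C\varrho^{-p}$. Together with the other bounds above, this shows that all quantities occurring in one step have modulus at most $\Lambda^{Cp^2}$. A step is a circuit of depth $(p\log\Lambda)^{O(1)}$ that uses sums, products, real parts and constants independent of the data. A small absolute error grows by a factor of at most $\Lambda^{Cp^2}$ per level. So $(p\log\Lambda)^{O(1)}$ digits are enough to preserve the bound $\tau^p$ in \eqref{eval}, and the cost in Corollary \ref{cor} remains $N(\log N)^{O(1)}$ when counted in bit operations.
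\end{remark}

\end{document}
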